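\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\T}{{\cal T}}
\newcommand{\En}{{\cal E}}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\Cyl}{{\rm Cyl}}
\newcommand{\Hess}{\mathop{\rm Hess}}
\newcommand{\ptr}{/\!/}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill\rule{2mm}{3mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Stochastic parallel transport and two-sided Ricci bounds
on RCD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(X,d,m)$ be an $\RCD(K,\infty)$ space, for instance a limit of
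manifolds with Ricci curvature at least $K$. Let $\{x_t:t\ge0\}$ be its
Brownian motion, with generator $\half\Delta$, semigroup $P_t$ and
filtration $\F_t$. Gigli's calculus \cite{G} provides tangent spaces
$T_xX$ for almost every $x$, a Levi-Civita derivative $\nabla$, a
connection Laplacian $\Delta_C$ and a measure valued Ricci tensor $\Ric$.
On a closed manifold, parallel transport along $x_\cdot$ is the solution
$A_t:T_{x_0}X\to T_{x_t}X$ of
\begin{equation}\label{par}
\langle A_tv,V(x_t)\rangle=\langle v,V(x_0)\rangle
+\int_0^t\langle A_sv,\nabla_{dx_s}V\rangle
+\half\int_0^t\langle A_sv,\Delta_CV(x_s)\rangle\,ds,
\end{equation}
where $V$ runs over the domain of $\Delta_C$ and $dx_s$ stands for the
martingale part of the motion. On $X$ there are no smooth charts in which
to solve (\ref{par}), and the paths may visit the null set where tangent
spaces are not defined. It has been an open problem to construct this
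transport and the Malliavin calculus that goes with it, and to decide
whether Naber's description of bounded Ricci curvature by inequalities on
path space \cite{N} holds for $\Ric$. These are the questions answered
here.

We show that (\ref{par}) has exactly one bounded solution $U_t$ adapted
to $\F_t$ (Theorem \ref{strong}). If $X$ is $\RCD(K,N)$ with $N<\infty$,
collapsed or not, it also has a solution $\ptr_t$ consisting of
isometries, given by a horizontal Brownian motion on the frame bundle
(Theorem \ref{frames}). That solution can carry more noise than the path,
and
$$U_t=\E\{\ptr_t\mid\F_t\}.$$
There is an explicit $m$-null set $Z$ such that $U_t=\ptr_t$ until the
path meets $Z$, while $U_t$ is singular afterwards (Theorem \ref{dich}).
Thus an isometric solution depending on the path alone exists if and only
if $Z$ has capacity zero. Both cases occur.

On every $\RCD(K,\infty)$ space we also obtain a damped transport
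$W_{s,t}$ for which Driver's formula holds, from every starting point
$x$, in the form
\begin{equation}\label{ibp}
\E_x\,dF(v^k)=\E_x\,F\int_0^\infty\langle k_s,dx_s\rangle,
\qquad v^k_t=\int_0^tW_{s,t}k_s\,ds.
\end{equation}
Here $F$ is cylindrical and $k$ is adapted and square integrable. With it
come the Clark--Ocone formula, the Bismut--Elworthy--Li formula and a
logarithmic Sobolev inequality on path space (Theorem \ref{clark},
Corollary \ref{cor}). Finally, if $D_sF$ denotes the gradient formed with
$U$, then $-\kappa\le\Ric\le\kappa$ if and only if
\begin{equation}\label{naber}
|\nabla\E_\cdot F|\le\E_\cdot\Big\{|D_0F|
+\frac\kappa2\int_0^\infty e^{\kappa r/2}|D_rF|\,dr\Big\}
\end{equation}
for all such $F$. Both are equivalent to the corresponding logarithmic
Sobolev and Poincar\'e inequalities (Theorem \ref{two}). No dimension
bound is needed for this.

\bigskip

For smooth manifolds these formulae are in \cite{Bi}, \cite{D},
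\cite{EL94} and \cite{FM}; see \cite{H} for the damped transport when
there is a boundary. On RCD spaces parallel transport has been studied
along families of absolutely continuous curves, by Gigli and Pasqualetto
\cite{GP} and, with an existence theorem in the non-collapsed case, by
Caputo, Gigli and Pasqualetto \cite{CGP}. Brownian paths lie outside that
theory. Braun \cite{B1}, \cite{B2} proved the semigroup dominations from
which we start. The closest work is Misumi's recent general theory of
stochastic parallel transport along Markov processes \cite{M}. It names,
as subjects for later work on RCD spaces, transport along Brownian
motion, Malliavin calculus, logarithmic Sobolev inequalities and the
characterization of two-sided Ricci bounds. Our abstract Lemma \ref{mf}
is a vector valued form of the classical theorem on subordinate
semigroups \cite[Ch.~III]{BG}. It should be compared with \cite{M}, and
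no novelty is claimed for it.

\bigskip

The method is taken from Elworthy and Li \cite{EL}. They reach
integration by parts on path space from a formula at one time, by
induction on the number of times. They note that the damped transport can
be used for this in place of a stochastic flow, and they recover
intrinsic objects by filtering out redundant noise. None of these steps
differentiates a parallel transport, so the full curvature tensor, which
we do not control, never enters. This lets us reverse the usual order:
the formulae on path space are proved first, in \S2, and (\ref{par}) is
deduced from them in \S3.

\section{From the heat flow on vector fields to path space}

{\bf A.} We assume that $m$ has full support, and use the following known
facts. The inner product of any $L^2$ space is written $(\cdot,\cdot)$.

\medskip\noindent
(F1) \cite{AGS}, \cite{AGMR}. The semigroup $P_t$ is conservative. It has
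kernels $p_t(x,\cdot)\ll m$ for all $x$ and $t>0$, which tend weakly to
$\delta_x$ as $t\to0$. It sends bounded functions to Lipschitz functions,
and $|\nabla P_tf|^2\le e^{-Kt}P_t|\nabla f|^2$. Sobolev functions with
bounded gradient have Lipschitz versions, which we always choose. The
Dirichlet form is local and quasi-regular.

Write $\PP_x$ for the law of the motion from $x$, and $\PP=\int\PP_x\,dm$
for the stationary, $\sigma$-finite, law. Let $\theta_s$ be the shift.
For $s>0$ the image of any $\PP_x$ under $\theta_s$ is absolutely
continuous with respect to $\PP$. So anything defined $\PP$-almost surely
is defined, after a positive shift, $\PP_x$-almost surely for every $x$.
Filtrations are given their usual augmentation.

\medskip\noindent
(F2) \cite[Ch.~4, 5]{FOT}, \cite[Ch.~VI]{MR}. If $g\in W^{1,2}$ is taken
quasi-continuous then $t\mapsto g(x_t)$ is continuous $\PP$-a.s. If
$g_k\to0$ in $W^{1,2}$ then, along a subsequence, $g_k(x_t)\to0$ locally
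uniformly in $t$, $\PP$-a.s. A Borel set has capacity zero if and only if
$\PP$-almost no path meets it.

\medskip\noindent
(F3) \cite{S}, \cite[\S3.2]{G}. Let $\Test$ be the set of bounded
Lipschitz $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$, and let
$\T=\{f\in\Test:\Delta f\in L^\infty\}$. Both are algebras, stable under
$P_t$ and dense in $W^{1,2}$. Let $f\in W^{1,2}$ be bounded and
Lipschitz, and let $\rho\in C_c^\infty(0,1)$ be a probability density.
Then the functions $\int\rho(s)P_{\epsilon s}f\,ds$ lie in $\T$. As
$\epsilon\to0$ they converge to $f$ pointwise and in $W^{1,2}$, with
uniform bounds on their values and gradients.

\medskip\noindent
(F4) \cite[\S\S1.4, 3.3--3.6]{G}. The module $L^2(TX)$ is the space of
$L^2$ sections of a measurable field of separable Hilbert spaces $T_xX$.
We fix measurable orthonormal bases $e_i(x)$, with $e_i(x)=0$ for
$i>\dim T_xX$, and so regard each $T_xX$ as a subspace of $\ell^2$.
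{\em Test fields} are finite sums of fields $\nabla f$ and $g\nabla f$
with $f,g\in\Test$. They have Hilbert--Schmidt covariant derivatives in
$L^2$, obeying the Leibniz rule, and $\Hess f=\nabla\nabla f$ is
symmetric. Inner products of test fields belong to $W^{1,2}$, with
$$d\langle V,Y\rangle(w)=\langle\nabla_wV,Y\rangle
+\langle V,\nabla_wY\rangle.$$
The forms $\En_C(V,V)=\int|\nabla V|^2dm$ and
$\En_H(V,V)=\int(|dV^\flat|^2+|{\rm div}\,V|^2)\,dm$ on test fields are
closable. Their closures have domains $H^{1,2}_C\supset H^{1,2}_H$ and
define semigroups $P^C_t=e^{t\Delta_C/2}$ and $P^H_t=e^{-t\Delta_H/2}$.
The Ricci tensor is a continuous symmetric bilinear map from $H^{1,2}_H$
to finite signed measures. For $f,\varphi\in\Test$,
\begin{equation}\label{ric1}
\Ric(V,Y)(X)=\En_H(V,Y)-\En_C(V,Y),\qquad
\Ric(\varphi V,Y)=\varphi\,\Ric(V,Y),
\end{equation}
\begin{equation}\label{ric2}
\int\varphi\,d\Ric(\nabla f,\nabla f)=-\int\Big(
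\half\langle\nabla\varphi,\nabla|\nabla f|^2\rangle
+\varphi\langle\nabla f,\nabla\Delta f\rangle
+\varphi|\Hess f|^2\Big)dm .
\end{equation}

\noindent
(F5) If $V\in H^{1,2}_C$ then $|V|\in W^{1,2}$ and
$|\nabla|V||\le|\nabla V|$, see \cite{DGP}. By \cite{B1}, \cite{B2}, for
$V\in L^2(TX)$ and $f\in W^{1,2}$,
$$|P^C_tV|\le P_t|V|,\qquad |P^H_tV|\le e^{-Kt/2}P_t|V|,\qquad
\nabla P_tf=P^H_t\nabla f .$$

We also need It\^o integrals. For $f\in\T$ the identity
$P_tf-f=\half\int_0^tP_s\Delta f\,ds$ holds everywhere, both sides being
continuous. Hence
$$M^f_t=f(x_t)-f(x_0)-\half\int_0^t\Delta f(x_s)\,ds$$
is a continuous martingale under every $\PP_x$. Since $\T$ is an algebra,
$d\langle M^f,M^g\rangle_t=\langle\nabla f,\nabla g\rangle(x_t)\,dt$. The
gradients of countably many elements of $\T$ are total in almost every
$T_xX$. So finite sums $k_s=\sum a^i_s\nabla f_i(x_s)$, with $a^i$
bounded and predictable, are dense among square integrable adapted
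processes $k_s\in T_{x_s}X$ on $[0,t]$. The map
$k\mapsto\sum\int_0^ta^i\,dM^{f_i}$ is an $L^2$ isometry, and we denote
its extension by $\int_0^t\langle k_s,dx_s\rangle$. The same definition
applies under $\PP$. In (\ref{par}) the integrand is given by
$\langle k_s,w\rangle=\langle A_sv,\nabla_wV\rangle$.

\bigskip

{\bf B.} By a {\em multiplicative functional} we mean a family of
$\F_t$-measurable linear maps $M_t:T_{x_0}X\to T_{x_t}X$, uniformly
bounded on bounded time intervals, such that $M_0=I$ and
$M_t=M_{s,t}M_s$ $\PP$-a.s. for each $s\le t$. Here
$M_{s,t}=M_{t-s}\circ\theta_s$.

\begin{lemma}\label{mf}
Let $S_t$ be a strongly continuous semigroup on $L^2(TX)$ with
$|S_tV|\le e^{ct}P_t|V|$. Up to modification there is a unique
multiplicative functional such that $S_tV(x)=\E_xM_t^*V(x_t)$ a.e. for
all $V$ and $t$. It satisfies $\|M_t\|\le e^{ct}$ and has a jointly
measurable version.
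\end{lemma}

\pf We may take $c=0$. Let $\pi=\{0=t_0<\dots<t_l=t\}$. By the Markov
property any such functional satisfies
\begin{equation}\label{fdd}
\E\,\langle M_tY(x_0),V(x_t)\rangle\prod_{j=1}^{l-1}f_j(x_{t_j})
=\big(Y,\,S_{t_1}f_1S_{t_2-t_1}\cdots f_{l-1}S_{t-t_{l-1}}V\big)
\end{equation}
for $Y,V\in L^2(TX)$ and bounded $f_j$. These identities determine the
conditional expectation of $M_t$ given $\F_t$, and uniqueness follows.

For a finitely supported rational sequence $a$ put $e_a=\sum a_ie_i$. If
$A,B$ have finite measure then
$$|(1_Ae_a,S_t(1_Be_b))|\le|a|\,|b|\;\PP(x_0\in A,\ x_t\in B).$$
The inner product is additive in $A$ and in $B$. It therefore has a
density, bounded by $|a||b|$, with respect to the law of $(x_0,x_t)$.
Outside a null set this density is bilinear in $a,b$. We obtain
contractions $L_t(x,y):T_xX\to T_yX$ with
$S_tV(x)=\E_xL_t(x,x_t)^*V(x_t)$. Set
$$M^\pi=L_{t_l-t_{l-1}}(x_{t_{l-1}},x_{t_l})\cdots L_{t_1}(x_0,x_{t_1}).$$
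Then (\ref{fdd}) holds for the partition $\pi$ with $M^\pi$ in place of
$M_t$. Putting some of the $f_j$ equal to $1$ and using the semigroup law
gives $\E\{M^{\pi'}\mid x_s,\,s\in\pi\}=M^\pi$ for $\pi'\supset\pi$.

Along an increasing sequence of partitions with mesh tending to zero,
each $M^\pi e_i$ is thus a bounded $\ell^2$ valued martingale. So $M^\pi$
converges strongly, almost surely, to a contraction $M_t$. Two such
sequences have the same limit as their common refinement, since each of
them generates $\F_t$. In particular (\ref{fdd}) holds for $M_t$, and
partitions containing $s$ give $M_t=M_{s,t}M_s$. Finally
$$\E|M_{t+\epsilon}^*V(x_{t+\epsilon})-M_t^*V(x_t)|^2
\le\E|M_\epsilon^*V(x_\epsilon)-V(x_0)|^2\le2(V,V-S_\epsilon V).$$
The matrix entries of $M_t$ are therefore locally continuous in measure,
and have measurable versions. \epf

Let $U$ and $W$ be the functionals associated to $P^C_t$ and $P^H_t$.
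Thus $\|U_{s,t}\|\le1$ and $\|W_{s,t}\|\le e^{-K(t-s)/2}$. By (F5),
\begin{equation}\label{comm}
\nabla P_{t-s}f(x_s)=\E\{W_{s,t}^*\nabla f(x_t)\mid\F_s\},\qquad f\in\T .
\end{equation}
For $s>0$ this holds under every $\PP_x$. The formula at one time is the
following.

\begin{lemma}\label{one}
For $f\in\T$, $0\le r\le t$ and every $x$, $\PP_x$-almost surely,
$$f(x_t)=P_{t-r}f(x_r)+\int_r^t
\big\langle\E_x\{W_{s,t}^*\nabla f(x_t)\mid\F_s\},dx_s\big\rangle .$$
\end{lemma}

\pf Divide $[r,t]$ by points $s_j$ at distance $\delta$ and put
$g_j=P_{t-s_j}f\in\T$. The variables
$$g_{j+1}(x_{s_{j+1}})-g_j(x_{s_j})
-\int_{s_j}^{s_{j+1}}\langle\nabla g_{j+1}(x_s),dx_s\rangle$$
are martingale differences bounded by $\delta\|\Delta f\|_\infty$. Their
sum tends to $0$ in $L^2(\PP_x)$ with $\delta$. The fields $\nabla P_af$,
$a\le t$, are uniformly bounded and depend continuously on $a$ in
$L^2(TX)$, and the law of $x_s$ is absolutely continuous for $s>0$. By
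dominated convergence the integrands tend to $\nabla P_{t-s}f(x_s)$ in
$L^2(ds\otimes\PP_x)$. Now use (\ref{comm}). \epf

{\bf C.} Let $\Cyl$ consist of the functions
$F=\phi(f_1(x_{t_1}),\dots,f_l(x_{t_l}))$, where $t_j\ge0$,
$\phi\in C^1(\R^l)$, and the $f_j\in W^{1,2}$ are bounded and Lipschitz.
Put $\nabla_jF=\partial_j\phi\cdot\nabla f_j(x_{t_j})$ and
$$dF(v)=\sum_j\langle\nabla_jF,v_{t_j}\rangle,\qquad
D_sF=\sum_{t_j\ge s}U_{s,t_j}^*\nabla_jF,\qquad
\tilde D_sF=\sum_{t_j\ge s}W_{s,t_j}^*\nabla_jF .$$
These do not depend on how $F$ is written, by locality of the gradient
and absolute continuity of the finite dimensional distributions.

\begin{theorem}\label{clark}
Let $F\in\Cyl$. For every $x\in X$,
\begin{equation}\label{co}
F=\E_xF+\int_0^\infty\big\langle\E_x\{\tilde D_sF\mid\F_s\},dx_s\big\rangle
\qquad\PP_x\hbox{-a.s.},
\end{equation}
and (\ref{ibp}) holds for all adapted $k$ with
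$\E_x\int_0^\infty|k_s|^2ds<\infty$. Moreover
$\E_\cdot F-\phi(0)\in W^{1,2}$ and
\begin{equation}\label{grad}
\nabla\E_\cdot F=\E_\cdot\tilde D_0F\qquad m\hbox{-a.e.}
\end{equation}
\end{theorem}

\pf First let $F=f_1(x_{t_1})\cdots f_l(x_{t_l})$ with $f_j\in\T$ and
$t_1<\dots<t_l$. For $l=1$, (\ref{co}) and (\ref{grad}) are Lemma
\ref{one} and (\ref{comm}). For $l>1$ write $r=t_{l-1}$ and
$$F'=\E_x\{F\mid\F_r\}=f_1(x_{t_1})\cdots f_{l-2}(x_{t_{l-2}})\,
(f_{l-1}P_{t_l-r}f_l)(x_r).$$
This is a product of the same kind with $l-1$ times. Multiplying the
formula of Lemma \ref{one} for $f_l$ by the other factors gives
$$F-F'=\int_r^{t_l}\big\langle\E_x\{\tilde D_sF\mid\F_s\},dx_s\big\rangle .$$
For $s\le r$ the Leibniz rule, (\ref{comm}) and the identity
$W_{s,t_l}^*=W_{s,r}^*W_{r,t_l}^*$ give
$\tilde D_sF'=\E_x\{\tilde D_sF\mid\F_r\}$. This holds for all $x$ if
$s>0$, and for almost all $x$ if $s=0$. So (\ref{co}) and (\ref{grad})
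pass from $F'$ to $F$, which completes the induction.

By linearity both formulae hold for polynomial $\phi$. For the general
case approximate $\phi$ locally in $C^1$ by polynomials with the same
value at $0$, and then the $f_j$ as in (F3). The bound on $W$ allows
passage to the limit, in $L^2(\PP_x)$ for (\ref{co}) and in $L^2(m)$ for
(\ref{grad}).

Lastly $dF(v^k)=\int_0^\infty\langle\tilde D_sF,k_s\rangle ds$, so
(\ref{ibp}) follows from (\ref{co}) and the It\^o isometry. \epf

Since $\Cyl$ is dense, (\ref{co}) shows that every square integrable
$\F_t$-martingale starting from $0$ is an integral
$\int\langle k,dx\rangle$, and in particular is continuous. This holds
under $\PP$ as well as under each $\PP_x$.

\begin{corollary}\label{cor}
(i) For $f\in L^2(m)$, $t>0$, almost every $x$ and all $v\in T_xX$,
$$\langle\nabla P_tf(x),v\rangle
=\frac1t\,\E_xf(x_t)\int_0^t\langle W_sv,dx_s\rangle .$$
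(ii) For every $x$, the operator $\tilde D$ is closable in $L^2(\PP_x)$,
and for $F\in\Cyl$ and $0<t\le\infty$,
$${\rm Ent}_{\PP_x}\big(\E_x\{F^2\mid\F_t\}\big)
\le2\,\E_x\int_0^t|\tilde D_sF|^2ds .$$
(iii) On the free path space, if $F\in\Cyl$ has $\phi(0)=0$,
$Y\in D({\rm div})$, and $k\in L^2(ds\otimes\PP)$ is adapted, then
$$\E\,dF\big(W_\cdot Y(x_0)+v^k\big)
=\E\,F\Big\{-{\rm div}\,Y(x_0)+\int_0^\infty\langle k_s,dx_s\rangle\Big\}.$$
\end{corollary}

\pf (i) For $f\in\T$ take $k_s=t^{-1}1_{[0,t]}(s)W_sv$ in (\ref{ibp}), so
that $v^k_t=W_tv$, and use (\ref{comm}). With $v=e_i(x)$ both sides are
bounded operators of $f$ on $L^2(m)$, which gives the general case.

(ii) Let $G\in\Cyl$ and let $k$ be bounded, adapted and zero for large
times. Formula (\ref{ibp}) for $FG$ says that
$$\E_x\int\langle\tilde D_sF,Gk_s\rangle ds
=\E_xF\Big\{G\int\langle k,dx\rangle-dG(v^k)\Big\}.$$
The products $Gk$ are total, so $\tilde D$ has a densely defined adjoint.
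For the inequality we follow Capitaine, Hsu and Ledoux \cite{CHL}. Put
$N_s=\E_x\{F^2+\epsilon\mid\F_s\}$. By (\ref{co}), It\^o's formula and
the conditional Cauchy--Schwarz inequality,
$${\rm Ent}_{\PP_x}N_t
=2\,\E_x\int_0^t\frac{|\E_x\{F\tilde D_sF\mid\F_s\}|^2}{N_s}\,ds
\le2\,\E_x\int_0^t|\tilde D_sF|^2ds .$$
Now let $\epsilon\to0$.

(iii) Integrate (\ref{ibp}) over $x$, and add the result of pairing
(\ref{grad}) with $Y$. \epf

\section{Geometric interpretation and the frame bundle}

{\bf A.} Call a filtered $\sigma$-finite measure space, with filtration
$\G_t$, an {\em extension} if it carries a process $x_\cdot$ of law $\PP$
which is $\G_t$-Markov with semigroup $P_t$. The $M^f$ are then
$\G_t$-martingales, so $\G_t$-adapted processes can be integrated. A
{\em solution} of (\ref{par}) is a measurable adapted process $A_t$ on an
extension, uniformly bounded on bounded time intervals, for which
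(\ref{par}) holds almost surely for each $t$, each $V\in D(\Delta_C)$ and
each $v=e_i(x_0)$.

\begin{lemma}\label{proj}
Let $w_t\in T_{x_t}X$ be a bounded measurable adapted process on an
extension. Suppose that for every $V\in D(\Delta_C)$
$$N^V_t=\langle w_t,V(x_t)\rangle-\langle w_0,V(x_0)\rangle
-\half\int_0^t\langle w_s,\Delta_CV(x_s)\rangle\,ds$$
is a martingale. Then the orthogonal projection of $N^V_t$ onto the space
of integrals $\int_0^t\langle k,dx\rangle$ is
$\int_0^t\langle w_s,\nabla_{dx_s}V\rangle$.
\end{lemma}

\pf Let $f\in\T$ and let $Y$ be a test field. By (F4),
$$(V,\nabla_{\nabla f}Y)=-(\nabla_{\nabla f}V,Y)-(V\Delta f,Y)$$
for test fields $V$, and by density for $V\in H^{1,2}_C$. The Leibniz
rule then gives
$\En_C(fV,Y)=\En_C(V,fY)-(2\nabla_{\nabla f}V+V\Delta f,Y)$. Hence
$V\in D(\Delta_C)$ implies $fV\in D(\Delta_C)$, with
$$\Delta_C(fV)=f\Delta_CV+V\Delta f+2\nabla_{\nabla f}V .$$
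Take right continuous versions of the martingales. The drift of
$f(x_t)\langle w_t,V(x_t)\rangle$ can be computed from It\^o's product
rule, and also from the hypothesis applied to $fV$. Comparison yields
$$\langle M^f,N^V\rangle_t
=\int_0^t\langle w_s,\nabla_{\nabla f}V(x_s)\rangle\,ds .$$
So $N^V-\int\langle w,\nabla_{dx}V\rangle$ has zero bracket with every
$M^f$, and therefore with every integral. \epf

\begin{theorem}\label{strong}
On any $\RCD(K,\infty)$ space $U$ is a solution of (\ref{par}). Every
solution $A$ satisfies $\E\{A_t\mid\F_t\}=U_t$. In particular $U$ is the
only solution adapted to $\F_t$.
\end{theorem}

\pf By multiplicativity
$\E\{U_t^*V(x_t)\mid\F_s\}=U_s^*P^C_{t-s}V(x_s)$. So $w_t=U_te_i(x_0)$
satisfies the hypothesis of Lemma \ref{proj}. By Theorem \ref{clark},
$N^V_t$ is itself an integral. It equals its projection, and this is
(\ref{par}).

Let $A$ be any solution. Fix $s$, $v=e_i(x_0)$ and a square integrable
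$\G_s$-measurable $G$. For $t\ge s$ define $Y_t\in L^2(TX)$ by
$(Y_t,V)=\E\,G\langle A_tv,V(x_t)\rangle$. The norm of $Y_t$ is locally
bounded, and (\ref{par}) gives
$$(Y_t,V)=(Y_s,V)+\half\int_s^t(Y_r,\Delta_CV)\,dr,\qquad V\in D(\Delta_C).$$
Projecting onto the spectral subspaces on which $\Delta_C$ is bounded, we
find $Y_t=P^C_{t-s}Y_s$. This means that
$\E\{A_t^*V(x_t)\mid\G_s\}=A_s^*P^C_{t-s}V(x_s)$ for all $V\in L^2(TX)$.
As $A_0=I$, iteration shows that $A_t$ satisfies (\ref{fdd}) with
$S=P^C$. These identities determine $\E\{A_t\mid\F_t\}$. \epf

{\bf B.} For the rest of this section suppose that $\dim T_xX=n$ almost
everywhere, with $1\le n<\infty$. By the theorem of Bru\`e and Semola
\cite{BS} this is so on every $\RCD(K,N)$ space, $N<\infty$, other than a
point. The bases $e_i$ identify the bundle of orthonormal frames
$u:\R^n\to T_xX$ with $X\times O(n)$. Give it the measure
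$\hat m=m\otimes du$, where $du$ is the Haar probability measure. The
next result is the construction of Eells, Elworthy and Malliavin in this
setting.

\begin{theorem}\label{frames}
There is an $\hat m$-symmetric Markov process $(x_t,u_t)$ on the frame
bundle which is an extension of Brownian motion, and for which the
isometries $\ptr_t=u_tu_0^{-1}$ solve (\ref{par}).
\end{theorem}

\pf For a vector field $V$ and $a\in\R^n$ put
$\ell_{V,a}(x,u)=\langle V(x),ua\rangle$. Let $\cal P$ be the algebra
generated by $\Test$ and by the $\ell_{V,a}$ with $V$ a test field. Its
elements are bounded and square integrable. Countably many of them
separate the points of a set of full measure and have no common zero
there, so $\cal P$ is dense in $L^2(\hat m)$. On formal polynomials in
the generators define $\hat\nabla$ by the Leibniz rule and
$$\hat\nabla f=\nabla f,\qquad
\langle\hat\nabla\ell_{V,a},w\rangle=\langle\nabla_wV,ua\rangle .$$

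We first show that $\bar\Phi=\int\Phi\,du$ belongs to $W^{1,2}$, with
\begin{equation}\label{avg}
\nabla\bar\Phi=\int\hat\nabla\Phi\,du .
\end{equation}
The multilinear form
$(v_1,\dots,v_p)\mapsto\int\prod_i\langle v_i,ua_i\rangle\,du$ is
invariant under $O(n)$. By Weyl's first fundamental theorem it is a
linear combination of products of inner products $\langle v_i,v_j\rangle$.
So for monomials, and hence in general, (\ref{avg}) follows from the
formula for $d\langle V,Y\rangle$ in (F4).

Apply (\ref{avg}) to a product $\Phi\Psi$. For a test field $b$ it gives
$$\int\langle\hat\nabla\Phi,\Psi b\rangle\,d\hat m
=-\int\Phi\big(\langle\hat\nabla\Psi,b\rangle
+\Psi\,{\rm div}\,b\big)\,d\hat m .$$
The fields $\Psi b$ are total in $L^2(\hat m;\R^n)$. Therefore
$\hat\nabla$ is well defined on $\cal P$, and closable. By polynomial
approximation its closure obeys the chain rule for $\psi(\Phi)$, when
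$\Phi\in\cal P$, $\psi\in C^1$ and $\psi(0)=0$. So the closure $\hat\En$
of $\int|\hat\nabla\Phi|^2d\hat m$ is a Dirichlet form. Let
$\hat P_t=e^{t\hat\Delta/2}$ be its semigroup.

By (\ref{avg}), $\hat\En(\Phi,f)=(\nabla\bar\Phi,\nabla f)=-(\Phi,\Delta f)$
for $\Phi\in\cal P$ and $f\in D(\Delta)$. Hence $\hat P_tf=P_tf$, and
$\hat P_t$ is conservative. Next fix a unit vector $a$. The isometry
$JV=\sqrt n\,\ell_{V,a}$ maps $H^{1,2}_C$ into the domain of $\hat\En$
and preserves the energy. Its adjoint is
$J^*\Phi=\sqrt n\int\Phi\,ua\,du$. For $\Phi\in\cal P$, Weyl's theorem
with one more argument writes $J^*\Phi$ as a sum of test fields
multiplied by constants or by bounded $W^{1,2}$ functions. Thus
$J^*\Phi\in H^{1,2}_C$, and as for (\ref{avg}),
$$\nabla_wJ^*\Phi=\sqrt n\int\langle\hat\nabla\Phi,w\rangle\,ua\,du .$$
It follows that $\hat\En(\Phi,JV)=\En_C(J^*\Phi,V)=-(\Phi,J\Delta_CV)$
for $V\in D(\Delta_C)$. So $\ell_{V,a}\in D(\hat\Delta)$ and
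$\hat\Delta\ell_{V,a}=\ell_{\Delta_CV,a}$.

Kolmogorov's theorem provides a stationary Markov process $(x_t,u_t)$
with semigroup $\hat P_t$ and initial measure $\hat m$. It is locally
continuous in measure, so it has a measurable version. Since
$\hat P_tf=P_tf$, we may take $x_\cdot$ continuous, and we have an
extension. The process $w_t=u_ta$ satisfies the hypothesis of Lemma
\ref{proj}. The martingale $N^V$ has stationary increments, so
$\E(N^V_t)^2$ is linear in $t$. Writing $\ell=\ell_{V,a}$, its slope is
$$\lim_{\epsilon\to0}\frac2\epsilon(\ell,\ell-\hat P_\epsilon\ell)
=\hat\En(\ell,\ell).$$
By the It\^o isometry the projection
$\int_0^t\langle u_sa,\nabla_{dx_s}V\rangle$ also has squared norm
$t\,\hat\En(\ell,\ell)$. It therefore equals $N^V_t$. This identity is
linear in $a$, so we may substitute the $\G_0$-measurable vector
$a=u_0^{-1}v$. The result is (\ref{par}). \epf

By L\'evy's theorem the anti-development $\int_0^tu_s^{-1}dx_s$ is a
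Brownian motion in $\R^n$.

\bigskip

{\bf C.} It remains to see how much is lost in filtering. Let
$V_1,V_2,\dots$ be test fields dense in $H^{1,2}_C$, and let $g_{ij}$ be
a quasi-continuous Borel version of $\langle V_i,V_j\rangle$. Set
$$Z=\{x:\hbox{the matrix }(g_{ij}(x))_{i,j\ge1}\hbox{ has rank less than }n\},
\qquad\tau=\inf\{t:x_t\in Z\}.$$
In the language of \cite{DGP}, $Z$ is where the capacitary tangent module
loses dimension. The $V_i$ span almost every $T_xX$, so $m(Z)=0$.

For $k\ge n$ let $\lambda_k$ be the $n$th largest eigenvalue of
$(g_{ij})_{i,j\le k}$. It is non-decreasing in $k$. By (F2), along almost
every path the $\lambda_k(x_t)$ are continuous and non-negative, and
$x_t\in Z$ exactly when they all vanish. So $\tau$ is a stopping time,
and $x_\tau\in Z$ when $\tau$ is finite. In particular $\PP(\tau=t)=0$
for each $t\ge0$.

\begin{theorem}\label{dich}
For each $t$, $\PP$-almost surely, $U_t$ is an isometry on $\{t<\tau\}$
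and is singular on $\{t>\tau\}$. Every isometric solution of (\ref{par})
equals $U_t$ on $\{t<\tau\}$. There is an isometric solution adapted to
$\F_t$ if and only if $Z$ has capacity zero.
\end{theorem}

\pf {\em Before $\tau$.} Consider the non-negative quadratic forms
$$q_\epsilon(V)=\E\big\{|V(x_\epsilon)|^2-|U_\epsilon^*V(x_\epsilon)|^2\big\}.$$
By Jensen's inequality $q_\epsilon(V)\le\|V\|^2-\|P^C_\epsilon V\|^2$.
Thus $q_\epsilon(V)\to0$ for all $V\in L^2(TX)$, and
$q_\epsilon(V)\le\epsilon\,\En_C(V,V)$ on $H^{1,2}_C$. For
$V\in D(\Delta_C)$, It\^o's formula applied to (\ref{par}) gives
$$q_\epsilon(V)=-\int_0^\epsilon\E\Big\{\sum_j|U_s^*\nabla_{e_j}V(x_s)|^2
+\langle U_s^*V(x_s),U_s^*\Delta_CV(x_s)\rangle\Big\}ds .$$
Since $q_s\to0$ pointwise on $L^2(TX)$, the integrand tends to
$\En_C(V,V)+(V,\Delta_CV)=0$ as $s\to0$. So $q_\epsilon(V)=o(\epsilon)$.
By density and the uniform bound, the same is true for all
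$V\in H^{1,2}_C$.

At almost every point $\sum_{i\le k}V_i\otimes V_i\ge\lambda_kI$. Hence
for any contraction $B$,
$$\sum_{i\le k}\big(|V_i|^2-|B^*V_i|^2\big)
\ge\lambda_k\,{\rm tr}(I-BB^*)\ge\lambda_k\big(1-(\det B)^2\big).$$
Here we used $1-\prod c_j\le\sum(1-c_j)$ for $c_j\in[0,1]$. Factor $U_t$
over $l$ equal intervals and use this inequality once more. By
stationarity,
$$\E\Big\{\inf_{s\le t}\lambda_k(x_s)\,\big(1-(\det U_t)^2\big)\Big\}
\le l\sum_{i\le k}q_{t/l}(V_i),$$
which tends to $0$ as $l\to\infty$. On $\{t<\tau\}$ the infimum is
positive for some $k$, by compactness of $[0,t]$. There $U_t$ is a
contraction with $|\det U_t|=1$, and so an isometry.

\medskip
{\em After $\tau$.} Let $Y^1,\dots,Y^n\in L^2(TX)$ be bounded, let $r>0$,
and put $\Xi^i_s=P^C_{r-s}Y^i$. We claim that almost surely on
$\{\tau<r\}$,
\begin{equation}\label{wedge}
|\Xi^1_s\wedge\dots\wedge\Xi^n_s|(x_s)\to0
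\quad\hbox{as $s\downarrow\tau$ through the rationals.}
\end{equation}
Fix $r'<r$. On $[0,r']$ each $\Xi^i$ is a $C^1$ curve in $H^{1,2}_C$. Its
orthogonal projection $\Theta^{i,k}$, in that space, onto the span of
$V_1,\dots,V_k$ converges to it in $C^1$. Almost everywhere, for all
rational $s\le r'$,
$$|\Xi^i_s-\Theta^{i,k}_s|\le|\Xi^i_0-\Theta^{i,k}_0|
+\int_0^{r'}|\dot\Xi^i_\sigma-\dot\Theta^{i,k}_\sigma|\,d\sigma .$$
By (F5) the right side tends to $0$ in $W^{1,2}$. By (F2), along a
subsequence, $|\Xi^i_s-\Theta^{i,k}_s|(x_s)\to0$ uniformly in these $s$,
almost surely. It is therefore enough to prove (\ref{wedge}) for the
$\Theta^{i,k}$, on $\{\tau<r'\}$. Their Gram matrix at $x_s$ has the form
$C_s\,(g_{pq}(x_s))_{p,q\le k}\,C_s^*$ with $C_s$ continuous. Its
determinant is continuous in $s$ and vanishes at $\tau$. This proves the
claim.

Now let $\xi=f_0(x_{t_0})\cdots f_{l-1}(x_{t_{l-1}})V(x_t)$, where
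$0=t_0<\dots<t_l=t$ and the $f_j$ and $V\in L^2(TX)$ are bounded. For
$t_{j-1}\le s<t_j$,
$$\E\{U_t^*\xi\mid\F_s\}
=f_0(x_{t_0})\cdots f_{j-1}(x_{t_{j-1}})\,U_s^*(P^C_{t_j-s}Y_j)(x_s)$$
for a bounded non-random field $Y_j\in L^2(TX)$. These martingales have
continuous versions, and $\|U_s\|\le1$. So (\ref{wedge}) and optional
stopping show that any $n$ vectors of this form satisfy
$$\E\{U_t^*\xi^1\mid\F_{\tau\wedge t}\}\wedge\dots\wedge
\E\{U_t^*\xi^n\mid\F_{\tau\wedge t}\}=0\quad\hbox{on }\{\tau<t\}.$$
By multilinearity and density this holds for all square integrable
$\F_t$-measurable $\xi^i\in T_{x_t}X$. Take $\xi^i=1_E(x_0)U_te_i(x_0)$,
with $E$ any set of finite measure. We get
$\det\E\{U_t^*U_t\mid\F_{\tau\wedge t}\}=0$ on $\{\tau<t\}$. Since
$\det^{1/n}$ is concave on non-negative matrices, Jensen's inequality
gives $\det U_t=0$ there.

\medskip
Finally, if $A$ is an isometric solution, Theorem \ref{strong} gives
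$\E\{|A_t-U_t|^2\mid\F_t\}=n-|U_t|^2$ in the Hilbert--Schmidt norm. This
is zero on $\{t<\tau\}$. By the same theorem an isometric solution
adapted to $\F_t$ exists exactly when $U$ is isometric, that is, when
$\tau=\infty$ almost surely. Now apply (F2). \epf

\noindent{\bf Remarks 3.5.}
(i) Suppose $X$ is a smooth weighted Riemannian manifold outside a closed
set of capacity zero. Smooth functions with compact support in the smooth
part are test functions, so $Z$ has capacity zero and $U=\ptr$.

(ii) On $X=[0,\infty)$ test fields vanish at $0$, and $\Delta_C$ is the
Dirichlet Laplacian. So $Z=\{0\}$ and $U_t=W_t=1_{\{t<\tau\}}$. If
$x_t=|\beta_t|$ for a linear Brownian motion $\beta$, an isometric
solution is ${\rm sgn}(\beta_0\beta_t)$. The redundant noise consists of
the signs of the excursions, as for Tanaka's equation; compare Le Jan and
Raimond \cite{LR}. The constant transport $1$ does not solve (\ref{par}),
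because it produces a local time term.

(iii) We do not determine $Z$ geometrically in general. In particular we
do not prove that it has capacity zero in every non-collapsed space
without boundary. The question of what $Z$ can be is raised in
\cite{BrG}.

\section{Two-sided bounds for the Ricci tensor}

We return to an arbitrary $\RCD(K,\infty)$ space. The two transports
together determine $\Ric$, including any singular part. Indeed by
(\ref{ric1}), for a test field $V$ and $\varphi\in\Test$,
$$\lim_{t\to0}\frac2t\,\E\,\varphi(x_0)
\langle(U_t-W_t)V(x_0),V(x_t)\rangle=\int\varphi\,d\Ric(V,V).$$
For $\kappa\ge0$ and $F\in\Cyl$ put
$$G_sF=|D_sF|+\frac\kappa2\int_s^\infty e^{\kappa(r-s)/2}|D_rF|\,dr .$$

\begin{theorem}\label{two}
The following are equivalent.
\begin{itemize}
\item[(a)] $-\kappa|V|^2m\le\Ric(V,V)\le\kappa|V|^2m$ for all
$V\in H^{1,2}_H$.
\item[(b)] Inequality (\ref{naber}) holds almost everywhere for all
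$F\in\Cyl$.
\item[(c)] ${\rm Ent}_{\PP_x}(\E_x\{F^2\mid\F_t\})
\le2\,\E_x\int_0^t(G_sF)^2ds$ for all $F\in\Cyl$, $x\in X$, $t>0$.
\item[(d)] ${\rm Var}_{\PP_x}(\E_x\{F\mid\F_t\})
\le\E_x\int_0^t(G_sF)^2ds$ for all $F\in\Cyl$, $x\in X$, $t>0$.
\end{itemize}
\end{theorem}

For smooth manifolds this is due to Naber \cite{N}; see also \cite{WW}.
The use of functions of two times below is his. He chooses functions
whose Hessian vanishes at a given point, which has no meaning here. We
keep the Hessian term instead, and remove it afterwards by Bakry's
self-improvement argument, as used in \cite{S}.

\bigskip

\pf Assume (a). By (\ref{ric1}), $\En_H-\En_C$ is given on test fields by
a self-adjoint operator $R$ on $L^2(TX)$ with $\|R\|\le\kappa$. Test
fields are a core for both forms, so $\Delta_H=-\Delta_C+R$. Again by
(\ref{ric1}), $R$ commutes with multiplication by test functions, and so
with all of $L^\infty(m)$. It is therefore a field of symmetric operators
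$R(x)$ with $\|R(x)\|\le\kappa$. Consider the series
$$\sum_{p\ge0}(-\half)^p\int_{0<r_1<\dots<r_p<t}
U_{r_p,t}R(x_{r_p})\cdots U_{r_1,r_2}R(x_{r_1})U_{r_1}\,dr .$$
It defines a multiplicative functional of norm at most $e^{\kappa t/2}$.
By the Markov property the associated semigroup is given by the
Dyson--Phillips series for $\half(\Delta_C-R)$, so it is $P^H_t$. By
Lemma \ref{mf} the sum is $W_t$. Hence
$$W_{s,t}=U_{s,t}-\half\int_s^tU_{r,t}R(x_r)W_{s,r}\,dr,\qquad
\tilde D_sF=D_sF-\half\int_s^\infty W_{s,r}^*R(x_r)D_rF\,dr,$$
and $|\tilde D_sF|\le G_sF$. Now (b) follows from (\ref{grad}), and (c)
from Corollary \ref{cor}(ii). Applying (c) to $1+\epsilon F$ and letting
$\epsilon\to0$ gives (d).

\medskip
Next we show that each of (b) and (d) implies
\begin{equation}\label{sq}
|\nabla\E_\cdot F|^2\le\E_\cdot(G_0F)^2\qquad m\hbox{-a.e.}
\end{equation}
For (b) this is Jensen's inequality. Assume (d). We may take $\phi(0)=0$,
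so that $g=\E_\cdot F\in W^{1,2}$. For $s\le\epsilon$ we have
$D_s(F\circ\theta_\epsilon)=U_{s,\epsilon}^*(D_0F)\circ\theta_\epsilon$,
whence
$G_s(F\circ\theta_\epsilon)\le e^{\kappa\epsilon/2}(G_0F)\circ\theta_\epsilon$.
So (d), for $F\circ\theta_\epsilon$ and $t=\epsilon$, gives
$$\frac1\epsilon\int_0^\epsilon P_s|\nabla P_{\epsilon-s}g|^2ds
=\frac{P_\epsilon g^2-(P_\epsilon g)^2}\epsilon
\le e^{\kappa\epsilon}P_\epsilon\big(\E_\cdot(G_0F)^2\big).$$
As $\epsilon\to0$ the two sides converge in $L^1(m)$ to those of
(\ref{sq}).

\medskip
It remains to derive (a) from (\ref{sq}). Let $f,\varphi\in\Test$ with
$\varphi\ge0$. Put $V=\nabla f$ and
$$I=\int\varphi|V|^2dm,\qquad A=\int\varphi|\Hess f|^2dm,$$
$$B=\half\int\langle\nabla\varphi,\nabla|V|^2\rangle dm,\qquad
C=\int\varphi\langle V,\nabla\Delta f\rangle dm .$$
Take $F=(1-b)f(x_0)+bf(x_t)$ with $b=\pm1$. Since $\Delta f\in W^{1,2}$,
$$\int\varphi|\nabla\E_\cdot F|^2dm=I+btC+o(t).$$
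On the other side $D_0F=(1-b)V(x_0)+bU_t^*V(x_t)$, so
$$\E_\cdot|D_0F|^2\le(1-b)^2|V|^2+2b(1-b)\langle V,P^C_tV\rangle
+b^2P_t|V|^2 .$$
We have $\En_C(\varphi V,V)=A+B$ and $|V|^2\in W^{1,2}$. Therefore
$$(\varphi V,P^C_tV)=I-\frac t2(A+B)+o(t),\qquad
(\varphi,P_t|V|^2)=I-tB+o(t),$$
and
$$\int\varphi\,\E_\cdot|D_0F|^2dm\le I-bt(A+B)+tA+o(t).$$
With $\lambda=e^{\kappa t/2}-1$ we also have
$(G_0F)^2\le(1+\lambda)(|D_0F|^2+\lambda|V(x_t)|^2)$. Integrate
(\ref{sq}) against $\varphi$ and compare the terms of order $t$. This
gives $b(A+B+C)\le A+\kappa I$.

By (\ref{ric2}), $A+B+C=-\int\varphi\,d\Ric(V,V)$. By (F3), non-negative
test functions suffice to compare finite measures. So
\begin{equation}\label{rough}
|\Ric(\nabla f,\nabla f)|\le\big(\kappa|\nabla f|^2+|\Hess f|^2\big)m,
\qquad f\in\Test .
\end{equation}

Let $f_1,\dots,f_l\in\Test$. Extend them to a sequence in $\Test$ whose
gradients are total in almost every $T_xX$. By (\ref{rough}) and
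polarization, $\Ric(\nabla f_i,\nabla f_j)=r_{ij}m$ with
$r_{ij}\in L^1(m)$. Apply (\ref{rough}) to $\psi(f_1,\dots,f_k)$, for all
$k$ and all polynomials $\psi$ with rational coefficients and
$\psi(0)=0$. By (\ref{ric1}), outside a single null set,
$$\Big|\sum\psi_i\psi_jr_{ij}\Big|
\le\kappa\Big|\sum\psi_i\nabla f_i\Big|^2
+\Big|\sum\psi_i\Hess f_i+\sum\psi_{ij}\nabla f_i\otimes\nabla f_j\Big|^2 .$$
At a fixed point this extends by continuity to all real values of the
derivatives $\psi_i$ and $\psi_{ij}=\psi_{ji}$. Prescribe $\psi_i=a_i$
for $i\le l$ and $\psi_i=0$ for $i>l$. The tensor $\sum a_i\Hess f_i$ is
symmetric and Hilbert--Schmidt, so $k$ and the $\psi_{ij}$ can be chosen
to make the last term as small as we wish. Thus almost everywhere, for
all $a\in\R^l$,
$$\Big|\sum a_ia_jr_{ij}\Big|\le\kappa\Big|\sum a_i\nabla f_i\Big|^2 .$$
With (\ref{ric1}) this proves (a) for test fields. By continuity (a)
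holds on $H^{1,2}_H$. \epf

\noindent{\bf Remark 4.2.}
For metric measure spaces Naber \cite{N} defines the norm of a parallel
gradient through variations of piecewise geodesics. Theorem \ref{two}
concerns the gradient formed with the solution of (\ref{par}). We do not
prove that the two norms agree on non-smooth spaces.

\end{document}
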